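\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[english]{babel}
\usepackage[citecolor=blue,colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Pm}{\mathsf{P}}
\newcommand{\ee}{\mathtt{e}}
\newcommand{\yy}{\mathtt{y}}
\newcommand{\ii}{\mathrm{i}}
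\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Diffusion-approximation of reversible diffusion-limited reactions by a renormalized stochastic reaction-diffusion system in space-dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the non-linear stochastic reaction-diffusion system with square-root noise coefficients describes reversible bimolecular reactions between Brownian particles beyond the Gaussian order, provided its reaction rates are renormalized. We consider about $\eps^{-1}$ particles with reaction radius $\eps$ in dimension three, with arbitrary diffusion coefficients, far from equilibrium and on arbitrary time intervals. The weak error is $o(\eps)$, with an algebraic rate, whereas the deterministic system and its Gaussian correction make an error of order $\eps$. The proof identifies the first correction to the law of mass action. To reach arbitrary times, we close the hierarchy of correlations by a duality argument.
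\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Reacting Brownian particles}\label{subsec:particles}

Our model case is the reaction
\begin{equation}\label{chemical}
A_1+A_3\rightleftharpoons A_2+A_4.
\end{equation}
More generally, we treat networks of reactions $A_i+A_j\rightleftharpoons A_k+A_l$ among species indexed by a finite set $I$. A molecule of species $i$ is a Brownian particle in $\T^3=\R^3/\Z^3$ with generator $\kappa_i\Delta$, $\kappa_i>0$. Its state is a point $z=(x,i)$ of $E=\T^3\times I$, which carries the product $dz$ of the Lebesgue and counting measures. Functions on $E$ are also seen as vector-valued functions of $x$, and functions on $E^2$ as matrix-valued functions of $(x,y)$. We write $\dual{\cdot}{\cdot}$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(E^k)$. The first marginal is denoted by $\Pm$: $(\Pm u)(z)=\int u(z,z')dz'$ for a function on $E^2$, and $(\Pm u)_i=\sum_ju_{ij}$ for a matrix.

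The network is given by numbers $\lambda_{ij}^{kl}\geq0$ and the associated operator $R$ on $\R^{I\times I}$:
\begin{equation}\label{rates}
\lambda_{ij}^{kl}=\lambda_{ji}^{lk}=\lambda_{kl}^{ij},\qquad (Ru)_{ij}=\sum_{k,l}\lambda_{ij}^{kl}(u_{ij}-u_{kl}).
\end{equation}
The operator $R$ is symmetric and non-negative. For \eqref{chemical}, $\lambda_{13}^{24}$ and the three rates obtained from it by symmetry equal $1$, and the others vanish. Let $\chi\geq0$ be a non-zero smooth radial function supported in the unit ball, and let $0<\eps\leq1/8$. A pair of molecules $(x,i),(y,j)$ turns into $(x,k),(y,l)$ at rate $\eps^{-2}\chi((x-y)/\eps)\lambda_{ij}^{kl}$. This is Doi's model, \cite{Doi76}. The number $N$ of molecules is conserved, and the generator on $E^N$ is $-H_N$, where
\begin{equation}\label{HN}
H_N=H_N^0+\sum_{1\leq j<j'\leq N}V_{jj'},\qquad H_N^0=-\sum_{j=1}^N\kappa(z_j)\Delta_{x_j},\qquad V=\frac1{\eps^2}\chi\Big(\frac{x-y}{\eps}\Big)R,
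\end{equation}
and $V_{jj'}$ is $V$ acting on the variables $(z_j,z_{j'})$. The initial configuration is a Poisson process of intensity $\eps^{-1}a_0$, where
\begin{equation}\label{data}
a_0\in C^\infty(E),\qquad a_0>0.
\end{equation}
We study the empirical measure $\mu^\eps_t=\eps\sum_j\delta_{z_j(t)}$. The scaling is the diffusion-limited scaling of Smoluchowski: each molecule has a number of encounters of order one per unit time, and each encounter leads to a reaction with a probability of order one.

\paragraph{Effective rates.} Let $D$ be the operator $(Du)_{ij}=(\kappa_i+\kappa_j)u_{ij}$ and let $\mathcal N$ be the convolution by $(4\pi|\xi|)^{-1}$ on $\R^3$. Let $\mathfrak m$ be the spectral measure of the non-negative operator $\chi^{1/2}\mathcal N\chi^{1/2}$ in the vector $\chi^{1/2}$. We set
\begin{equation}\label{Rstar}
R_*=\int R(1+sD^{-1}R)^{-1}\,\mathfrak m(ds).
\end{equation}
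The integrand is symmetric and equals $s^{-1}D[1-(1+sD^{-1}R)^{-1}]$, where $(1+sD^{-1}R)^{-1}$ is a stochastic matrix. So $R_*$ is again of the form \eqref{rates}, with rates $\lambda_{*ij}^{kl}\geq0$. Let $(\mathbf e_i)$ be the canonical basis of $\R^I$. For $\alpha=(i,j,k,l)$, put
\[
\ell_\alpha=\mathbf e_k+\mathbf e_l-\mathbf e_i-\mathbf e_j,\qquad r_\alpha(u)=\tfrac12\lambda_{*ij}^{kl}u_iu_j.
\]
The law of mass action is the system
\begin{equation}\label{RD}
\partial_ta-\kappa\Delta a=f(a),\quad a(0)=a_0,\qquad f(a)=\sum_\alpha\ell_\alpha r_\alpha(a)=-\Pm R_*(a\otimes a).
\end{equation}
The function $f$ is quasi-positive and satisfies $\sum_if_i=0$, $\sum_if_i(a)\ln a_i\leq0$ and $|f'(a)|\leq C|a|$. Under these conditions, bounded non-negative data on $\R^3$ give a unique global classical solution, \cite{Sou18}. This solution is periodic and smooth. Since $f_i(a)\geq-C|a|a_i$, it is bounded from below by a positive constant on every interval $[0,T]$. From now on $T>0$ is fixed and arbitrary.

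\subsection{The renormalized stochastic system}\label{subsec:SPDE}

The formal expansion of the generator, as carried out for \eqref{chemical} by Leocata and Vovelle in \cite[Section~1.4 and Remark~1.2]{LV24}, suggests adding to \eqref{RD} the noise $\sqrt\eps\,d\mathcal M(u)$, where
\begin{equation}\label{noise}
d\mathcal M_i(u)=\nabla\cdot\big(\sqrt{2\kappa_iu_i}\,dW_i\big)+\sum_\alpha\ell_{\alpha,i}\sqrt{r_\alpha(u)}\,dB_\alpha.
\end{equation}
Here the $W_i$ and $B_\alpha$ are independent cylindrical Wiener processes on $L^2(\T^3;\R^3)$ and $L^2(\T^3)$ respectively. This noise has to be regularized, even when there is no reaction, \cite{KLvR19}. Let $\theta$ be a smooth even probability density supported in the unit ball, let $\theta_\delta=\delta^{-3}\theta(\cdot/\delta)$, and let $c_\theta=\mathcal N(\theta*\theta)(0)>0$. We replace $u\otimes u$ by the renormalized product
\begin{equation}\label{product}
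Q(u)=u\otimes u-\eps\diag(\theta_\delta*\theta_\delta*u)+c_\theta\frac\eps\delta D^{-1}R_*(u\otimes u).
\end{equation}
To define the square roots, we set $u_i^\flat=\varpi(u_i)$. Here $\varpi\colon\R\to(0,\infty)$ is any smooth function with compactly supported derivative that equals the identity near the range of $a$ on $[0,T]$. The stochastic system is
\begin{equation}\label{SS}
\begin{split}
du-\kappa\Delta u\,dt&=-\Pm R_*Q(u^\flat)\,dt+\sqrt\eps\;\theta_\delta*d\mathcal M(u^\flat),\\
u(0)&=a_0+\sqrt\eps\;\theta_\delta*(\sqrt{a_0}\,W_0),
\end{split}
\end{equation}
where $W_0$ is an independent white noise on $E$. The drift is Lipschitz continuous on $L^2(E)$, and so is the noise coefficient, with values in Hilbert--Schmidt operators. Hence \eqref{SS} has a unique global mild solution $u^{\eps,\delta}$, \cite[Chapter~7]{DPZ14}.

\begin{remark}[The four-species reaction]\label{rk:four}
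For \eqref{chemical}, set $d_s=(\kappa_1+\kappa_3)^{-s}+(\kappa_2+\kappa_4)^{-s}$. Then $RD^{-s}R=d_sR$, so $R_*=\mathsf kR$ with $\mathsf k=\int(1+sd_1)^{-1}\mathfrak m(ds)$. The second term of \eqref{product} does not contribute, and the reaction term in \eqref{SS} is, up to the truncation,
\[
\mathsf k\Big(1+c_\theta\mathsf kd_1\frac\eps\delta\Big)(-1)^i(u_1u_3-u_2u_4).
\]
The chemical noise has the coefficients $(-1)^i\sqrt{\mathsf ku_1u_3}$ and $(-1)^i\sqrt{\mathsf ku_2u_4}$, of the form proposed in \cite{LV24}.
\end{remark}

\subsection{Main result}\label{subsec:main}

Throughout, $\varphi=(\varphi_1,\dots,\varphi_m)$ is a family of functions in $C^\infty(E)$, and $F\in C^4(\R^m)$ has derivatives of at most polynomial growth.

\begin{theorem}[Diffusion-approximation]\label{th:main}
There is a universal exponent $\gamma>0$ with the following property. Assume \eqref{rates} and \eqref{data}. For all $T$, $F$, $\varphi$, there is a constant $C$ such that, for $\eps^{1/3}\leq\delta\leq1/8$,
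\begin{equation}\label{main}
\sup_{0\leq t\leq T}\Big|\E F(\dual{\mu_t^\eps}{\varphi})-\E F(\dual{u_t^{\eps,\delta}}{\varphi})\Big|\leq C\big(\eps^{1+\gamma}+\eps\delta^{1/2}+\eps^2\delta^{-6}\big).
\end{equation}
In particular, if $\delta=\eps^\beta$ with $0<\beta<1/6$, the error is $O(\eps^{1+\gamma'})$ for some $\gamma'>0$.
\end{theorem}

The theorem is proved by computing the term of order $\eps$ on both sides. For a matrix-valued function $s$ on $\T^3$, let $\iota_0s$ be the measure $s(x)\delta(x-y)$ on $E^2$. Define the pair correlation $G$ by
\begin{equation}\label{G}
(\partial_t+H_2^0)G=\J G+\iota_0S,\quad G(0)=0,\qquad S(t,x)=-R_*(a\otimes a)(t,x),
\end{equation}
where $(\J G)(x,y)=f'(a(x))G(x,y)+G(x,y)f'(a(y))^{\mathsf T}$. The function $G$ has a Coulomb singularity on the diagonal. Its finite part
\begin{equation}\label{fp}
G^{\rm fp}(t,x)=\lim_{r\to0}\Big[\frac{G(t,x,x+r)+G(t,x,x-r)}2-\frac{D^{-1}S(t,x)}{4\pi|r|}\Big]
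\end{equation}
exists in $L^1(0,T;L^2(\T^3))$ by Lemma~\ref{lem:fp}. We define $b$ and $\mathsf C$ by
\begin{equation}\label{b}
\partial_tb-\kappa\Delta b=f'(a)b-\Pm R_*G^{\rm fp},\quad b(0)=0,\qquad\mathsf C=\iota_0\diag(a)+G.
\end{equation}

\begin{theorem}[First correction to the law of mass action]\label{th:expansion}
Under the same assumptions, uniformly in $t\in[0,T]$,
\begin{equation}\label{expansion}
\E F(\dual{\mu_t^\eps}{\varphi})=F+\eps\Big[\sum_j\partial_jF\,\dual{b(t)}{\varphi_j}+\frac12\sum_{j,j'}\partial_j\partial_{j'}F\,\dual{\mathsf C(t)}{\varphi_j\otimes\varphi_{j'}}\Big]+O(\eps^{1+\gamma}),
\end{equation}
where $F$ and its derivatives are evaluated at $\dual{a(t)}{\varphi}$.
\end{theorem}

The correction is of the order of the square root of the volume fraction $\eps^2$. It is non-local in space and time, and it depends on the microscopic reaction mechanism only through $R_*$. The next statement shows that both the non-linearity of \eqref{SS} and its renormalization are needed.

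\begin{proposition}\label{prop:sharp}
Consider the reaction \eqref{chemical} and assume $f(a_0)\not\equiv0$.
\begin{enumerate}
\item As $t\to0$, $t^{-1/2}b(t)\to\frac12\pi^{-3/2}\mathsf kd_{3/2}f(a_0)$ in $L^2$. For small $t>0$, every approximation with mean $a$ therefore makes an error of exact order $\eps$ on some linear observable. This applies in particular to the Gaussian approximation.
\item If the last term of \eqref{product} is omitted, then $\E u^{\eps,\delta}=a+\eps\delta^{-1}b_1+O(\eps+\eps^2\delta^{-6})$ in $L^2$, where $b_1$ is independent of $\eps,\delta$ and $t^{-1}b_1(t)\to-c_\theta\mathsf kd_1f(a_0)$ as $t\to0$.
\end{enumerate}
\end{proposition}

Thus, for $\delta=\eps^\beta$ as in Theorem~\ref{th:main}, the stochastic system without renormalization is less accurate than the deterministic one.\medskip

The starting point of this work is \cite{LV24}. Global regular solutions are constructed there for the stochastic system associated with \eqref{chemical}, in dimension at most two, with a small finite-dimensional noise and modified coefficients. The relation with a particle system is formal, and the non-linear diffusion-approximation is distinguished from the linear equations given by central limit theorems. Theorem~\ref{th:main} makes this relation rigorous and measures what the non-linearity brings. For well-mixed reactors, the accuracy of the chemical Langevin equation is analysed in \cite{GTS11}.

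Gaussian fluctuations of spatial reacting systems are obtained in \cite{DMFL86} on the lattice, and in \cite{HIMS22} for Brownian particles with a macroscopic reaction radius. In the diffusion-limited scaling, laws of large numbers for coagulation and annihilation go back to \cite{LN80,Szn87,HR07}, and equilibrium fluctuations in the plane are treated in \cite{RR10}. Weak errors beyond the Gaussian order are proved for regularized Dean--Kawasaki equations in \cite{CF23,DKP22} for independent particles, and in \cite{CFIR23,DJP25} for smooth mean-field forces. We do not know of an earlier result of this kind for local chemical reactions. Here an encounter changes the local pair distribution by a factor of order one, and the non-linearity is evaluated exactly where the correlations are singular.

Both effects that we establish are expected in chemical physics. Corrections of the order of the square root of the volume fraction are predicted or measured in \cite{FD76,GS02,WF12,DYK18}. Rates that depend on the mesh are used in lattice simulations, \cite{EC09,HHP14}.\medskip

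The proof combines several ideas. We expand the correlation functions around the Poisson state, as in \cite{DMP91,PPS19}. We factor out the short-range pair structure. This is a triangular version of the Bogoliubov transformation used for the Gross--Pitaevskii regime in \cite{BdOS15}, and our two-particle analysis follows the resolvent expansions for point interactions of \cite{AGHH05}. The a priori bound that closes the hierarchy comes from the backward Kolmogorov equation, an idea of Bresch, Duerinckx and Jabin, \cite{BDJ24}. In their mean-field setting it gives a rate whose exponent decays exponentially in time (see \cite{KJ26} for optimal rates under further regularity). We apply it instead to the difference between the exact hierarchy and the hierarchy truncated at a large degree $L$. The residual is an arbitrarily high power of $\eps$, so the loss in the exponent does no harm.\medskip

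Section~\ref{sec:two} contains the two-particle estimates. The truncated hierarchy is estimated in Section~\ref{sec:L2}, and compared with the exact one in Section~\ref{sec:duality}. The results stated above are proved in Section~\ref{sec:expansion}. Constants in $\lesssim$ and $O(\cdot)$ never depend on $\eps$, $\delta$ or $t\in[0,T]$, and we may assume $\eps$ small.

\begin{remark}[Scope]
The exponent $\gamma$ and the condition $\beta<1/6$ are not optimized. The positivity of $a_0$ is used in Section~\ref{sec:duality} and for the square roots in \eqref{noise}. Networks in detailed balance with respect to positive integer weights $\pi_i$ reduce to the symmetric case \eqref{rates}: split species $i$ into $\pi_i$ identical copies and use the rates $\lambda_{ij}^{kl}/(\pi_k\pi_l)$.
\end{remark}

\section{Two-particle estimates}\label{sec:two}

Let $\K=(\omega+H_2^0)^{-1}$, where the constant $\omega\geq1$ is fixed in \eqref{eta-small} below. Let $\mathbb B$ be the ball of radius $2$ in $\R^3$. For a matrix-valued function $\sigma(x,\xi)$ on $\T^3\times\mathbb B$, extended by zero in $\xi$, and for $0<\delta\leq1/8$, set
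\[
\bar\sigma(x)=\int\sigma(x,\xi)d\xi,\qquad\iota_\delta\sigma(x,x+r)=\delta^{-3}\sigma(x,r/\delta),\qquad|\sigma|_n=\sum_{p\in2\pi\Z^3}\langle p\rangle^n\|\hat\sigma(p,\cdot)\|_{L^2(\mathbb B)}.
\]
Here $\hat\sigma$ is the Fourier transform in $x$ and $\langle p\rangle=1+|p|$. The words even and odd refer to $\xi$.

\begin{lemma}[Concentrated sources]\label{lem:source}
With a constant $C$ independent of $\omega$,
\begin{equation}\label{source1}
\sup_z\|\K\iota_\delta\sigma(z,\cdot)\|\leq C\omega^{-1/4}|\sigma|_0.
\end{equation}
Moreover
\begin{equation}\label{source2}
\|\K\iota_\delta\sigma\|_{H^{1/4}}+\delta^{-1/2}\|\K\iota_\delta\sigma-\K\iota_0\bar\sigma\|\lesssim|\sigma|_0,
\end{equation}
and, for $\xi\in\mathbb B$,
\begin{equation}\label{source3}
\delta\,\K\iota_\delta\sigma(x,x+\delta\xi)=D^{-1}\mathcal N\sigma+\delta(\mathcal O\sigma+\Gamma\bar\sigma)+\delta^2\mathcal R_\delta\sigma.
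\end{equation}
The operators in \eqref{source3} commute with translations in $x$, and $\mathcal N$ acts on $\xi$. On the Fourier mode $p$, the operators $\mathcal O$ and $\mathcal R_\delta$ map $L^2(\mathbb B)$ to $L^\infty(\mathbb B)$ with norms $O(\langle p\rangle)$ and $O(\langle p\rangle^2)$. The operator $\mathcal O$ exchanges even and odd functions, and $\Gamma$ is a Fourier multiplier with symbol $\Gamma(p)=O(\langle p\rangle)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:source}]
Fix a component $(i,j)$, write $D$ for $\kappa_i+\kappa_j$, and put $p_*=\kappa_ip/D$. The operator $H_2^0$ multiplies $e^{\ii p\cdot x+\ii p'\cdot r}$ by
\begin{equation}\label{symbol}
\mathsf h(p,p')=D|p'-p_*|^2+\kappa_i\kappa_j|p|^2/D.
\end{equation}
By Poisson summation, $\K$ acts on the mode $p$ as the convolution in $r$ by
\[
K_p(r)=\sum_{n\in\Z^3}\frac{e^{\ii p_*\cdot(r+n)-m_p|r+n|}}{4\pi D|r+n|},\qquad m_p^2=\frac\omega D+\frac{\kappa_i\kappa_j|p|^2}{D^2}.
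\]
We have $|K_p|\leq K_0$ and $\|K_0\|^2=\sum_{p'}(\omega+D|p'|^2)^{-2}\leq C\omega^{-1/2}$, so Young's inequality gives \eqref{source1}. A Taylor expansion gives
\begin{equation}\label{Kp}
K_p(r)=\frac1{4\pi D|r|}+\frac{\ii p_*\cdot r}{4\pi D|r|}+\Gamma(p)+O(\langle p\rangle^2|r|),\qquad|r|\leq\tfrac12,
\end{equation}
where $\Gamma(p)$ is $-m_p/(4\pi D)$ plus the value at $r=0$ of the terms with $n\neq0$. Taking $r=\delta(\xi-\xi')$ yields \eqref{source3}. Finally, Sobolev's embedding in $r$ gives $H^{7/4}(E^2)\subset C_r(L^2_x)$ and $H^2(E^2)\subset C^{1/2}_r(L^2_x)$. By duality, $\|\iota_\delta\sigma\|_{H^{-7/4}}\lesssim|\sigma|_0$ and $\|\iota_\delta\sigma-\iota_0\bar\sigma\|_{H^{-2}}\lesssim\delta^{1/2}|\sigma|_0$. This proves \eqref{source2}.
\end{proof}

\begin{lemma}[Finite part]\label{lem:fp}
The function $\tilde G=G-\K\iota_0S$ satisfies $\|\tilde G(t)\|+t^{7/8}\|\tilde G(t)\|_{H^{7/4}}\lesssim1$. The limit \eqref{fp} exists, and $G^{\rm fp}(t,x)=\Gamma S(t,x)+\tilde G(t,x,x)$.
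\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:fp}]
We have $\K\iota_0S\in C^1([0,T];L^2)$ and
\begin{equation}\label{Gtilde}
(\partial_t+H_2^0-\J)\tilde G=(\J+\omega-\partial_t)\K\iota_0S,\qquad\tilde G(0)=-\K\iota_0S(0).
\end{equation}
The bound follows from Duhamel's formula. The formula for $G^{\rm fp}$ then follows from \eqref{Kp} and the embedding $H^{7/4}\subset C_r(L^2_x)$.
\end{proof}

The effect of a complete encounter is described by the operator $\TT=\eps^{-1}(V-V(\omega+H_2)^{-1}V)$. By the resolvent identity,
\begin{equation}\label{LS}
\TT h=\eps^{-1}V(h-\eps\K\TT h).
\end{equation}

\begin{lemma}[Collision operator]\label{lem:T}
Let $h\in C^\infty(E^2)$ and $h^0(x)=h(x,x)$. Then $\TT h=\iota_\eps\sigma$, where $\sigma$ is supported in $|\xi|\leq1$, $|\sigma|_1$ is bounded independently of $\eps$ and $\omega$, and
\begin{equation}\label{T1}
\bar\sigma=R_*h^0-\eps R_*\Gamma R_*h^0+O(\eps^2)\quad\text{in }L^\infty.
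\end{equation}
For $\phi\in C^\infty(E)$ and $c\in L^2(E)$,
\begin{equation}\label{T2}
\dual{\TT(\phi\otimes1)}{a\otimes c+c\otimes a}=-\dual{\phi}{f'(a)c}+O(\eps\|c\|).
\end{equation}
The constants are bounded by multiples of $\|h\|_{C^{n_0}}$ or $\|\phi\|_{C^{n_0}}$, for a universal integer $n_0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:T}]
Let $\mathsf W=(\chi(\xi)R)^{1/2}$ and $h_\eps(x,\xi)=h(x,x+\eps\xi)$. Equation \eqref{LS} says that $\sigma=\mathsf W\mathsf y$, where
\[
(1+\mathsf B_\eps)\mathsf y=\mathsf Wh_\eps,\qquad(\mathsf B_\eps\mathsf y)(x,\xi)=\eps\mathsf W(\K\iota_\eps\mathsf W\mathsf y)(x,x+\eps\xi).
\]
The operator $\mathsf B_\eps$ is non-negative on $L^2(\T^3\times\mathbb B)$ and commutes with translations in $x$. So $(1+\mathsf B_\eps)^{-1}$ is a contraction for each norm $|\cdot|_n$, which gives the bound on $|\sigma|_1$.

We have $h_\eps=h^0+\eps h^1+O(\eps^2)$ with $h^1$ odd, and \eqref{source3} expands $\mathsf B_\eps$ around $\mathsf B_0=\mathsf WD^{-1}\mathcal N\mathsf W$. The operator $\Theta=\mathsf W(1+\mathsf B_0)^{-1}\mathsf W$ preserves parity. By the spectral theorem and \eqref{Rstar}, $\overline{\Theta s}=R_*s$ whenever $s$ is independent of $\xi$. Solving order by order, and bounding the remainder by the contraction property, we get
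\[
\sigma=\Theta h^0+\eps\Theta\big(h^1-\mathcal O\Theta h^0-\Gamma R_*h^0\big)+O(\eps^2)
\]
in the norm $|\cdot|_0$. The function $\Theta(h^1-\mathcal O\Theta h^0)$ is odd, and \eqref{T1} follows.

For \eqref{T2}, we integrate $\sigma_{ij}(x,\xi)$ against $a_i(x)c_j(x+\eps\xi)+c_i(x)a_j(x+\eps\xi)$. After the change of variable $x\mapsto x-\eps\xi$ in the first term, the shift acts only on $a$ and $\sigma$. Removing it costs $O(\eps|\sigma|_1\|c\|)$. We conclude by \eqref{T1} and the identity $f'(a)c=-\Pm R_*(a\otimes c+c\otimes a)$.
\end{proof}

\begin{lemma}[Collision identity]\label{lem:collision}
Suppose that $(\partial_t+H_2^0)w+V(w+n)=g$, with $w\in C([0,T];L^2(E^2))$ and $n,g\in L^1(0,T;L^2(E^2))$. Then, for smooth $h$,
\begin{equation}\label{collision}
\int_0^t\dual{h}{\eps^{-1}V(w+n)}=\int_0^t\dual{\TT h}{n}+\Big\langle\K\TT h,\int_0^t(g+\omega w)-w(t)+w(0)\Big\rangle.
\end{equation}
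\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:collision}]
By \eqref{LS}, $\dual{h}{\eps^{-1}V(w+n)}=\dual{\TT h}{w+n}+\dual{\K\TT h}{V(w+n)}$. Insert the equation in the last term, and use $H_2^0\K\TT h=\TT h-\omega\K\TT h$.
\end{proof}

We can now define the short-range pair structure $\eta$, a symmetric function on $E^2$, and two residuals:
\begin{equation}\label{eta}
\eta=-\eps\K\TT(a\otimes a),\qquad\ee_1=f(a)+\Pm\TT(a\otimes a),\qquad\ee_2=\partial_t\eta-\omega\eta.
\end{equation}
By \eqref{LS},
\begin{equation}\label{eta-eq}
V(a\otimes a+\eta)=\eps\TT(a\otimes a)=-(\omega+H_2^0)\eta.
\end{equation}
Let $\zeta_0=1/\min_{[0,T]\times E}a$. By \eqref{source1} and Lemma~\ref{lem:T}, we can fix $\omega$, independently of $\eps$, so that
\begin{equation}\label{eta-small}
\|\eta(t)\|\leq\frac{\eps}{16\zeta_0},\qquad0\leq t\leq T.
\end{equation}
The same lemmas give
\begin{equation}\label{residuals}
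\sup_z\|\eta(z,\cdot)\|+\|\ee_1\|+\|\ee_2\|\lesssim\eps,\qquad\ee_1=\eps\Pm R_*\Gamma S+O(\eps^2).
\end{equation}

\section{An \texorpdfstring{$L^2$}{L2}-estimate on the correlations}\label{sec:L2}

\subsection{The hierarchy}

We identify a sequence $w=(w_k)_{k\geq0}$ of symmetric functions on $E^k$ with the formal series $w(\phi)=\sum_k\dual{w_k}{\phi^{\otimes k}}/k!$, and we denote by $w'$, $w''$ its derivatives in $\phi$. The series is called a polynomial if it has finitely many terms. The projection on the degrees $k\leq L$ is denoted by $\Pi_L$. Terms of negative degree are zero.

The correlation functions $\rho_k$ of the particle system are defined by $\rho(\phi)=\E\prod_j(1+\eps\phi(z_j))$. Thus $\dual{\rho_k}{h}$ is the expectation of $\eps^k\sum h(z_{j_1},\dots,z_{j_k})$, the sum being over distinct indices. Applying \eqref{HN} to the product gives
\begin{equation}\label{BBGKY}
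\partial_t\rho=\dual{\phi}{\kappa\Delta\rho'}-\dual{\tfrac12\phi\otimes\phi+\eps^{-1}\phi\otimes1}{V\rho''},\qquad\rho(0)=e^{\dual{a_0}{\phi}}.
\end{equation}
We change unknowns as follows:
\begin{equation}\label{vw}
\rho=e^{\dual{a}{\phi}}v,\qquad v=\mathsf E_\eta w,\qquad\mathsf E_\eta(\phi)=\exp\big(\tfrac12\dual{\eta}{\phi\otimes\phi}\big).
\end{equation}
With $a_\phi=a+\int\eta(\cdot,z)\phi(z)dz$, we have
\[
\rho''=e^{\dual a\phi}\mathsf E_\eta\big[w''+n+(a\otimes a+\eta)w\big],\qquad n:=a_\phi\otimes w'+w'\otimes a_\phi+(a_\phi\otimes a_\phi-a\otimes a)w.
\]
By \eqref{RD} and \eqref{eta-eq}, the hierarchy \eqref{BBGKY} becomes $\partial_tw=\LL_tw$, $w(0)=\mathsf E_{-\eta(0)}$, where
\begin{equation}\label{L}
\LL_tw=\dual{\phi}{\kappa\Delta w'}-\dual{\tfrac12\phi\otimes\phi+\eps^{-1}\phi\otimes1}{V(w''+n)}-\big(\dual{\phi}{\ee_1}+\tfrac12\dual{\phi\otimes\phi}{\ee_2}\big)w.
\end{equation}
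We now write this equation degree by degree. If $Z$ is a set of variables, $w(Z)$ stands for $w_{|Z|}(Z)$. For $|Z|=k-2$, the kernel of $n$ is
\begin{multline}\label{nk}
n_k(z_1,z_2;Z)=\sum_{(j,j')=(1,2),(2,1)}\Big[a(z_j)w(z_{j'},Z)+\sum_{z\in Z}\eta(z_j,z)\big(w(z_{j'},Z\setminus z)+a(z_{j'})w(Z\setminus z)\big)\Big]\\
+\sum_{z\neq z'\in Z}\eta(z_1,z)\eta(z_2,z')w(Z\setminus\{z,z'\}).
\end{multline}
Let $n_k^{jj'}$ be the same function with $(z_j,z_{j'})$ as the distinguished pair. Then, with $Z_k=\{z_1,\dots,z_k\}$,
\begin{equation}\label{wk}
(\partial_t+H_k)w_k=-\sum_{j<j'}V_{jj'}n_k^{jj'}+g_k,
\end{equation}
where
\begin{multline}\label{gk}
g_k=-\frac1\eps\sum_{j=1}^k\int V_{j,k+1}\big(w_{k+1}+n_{k+1}^{j,k+1}\big)dz_{k+1}\\
-\sum_j\ee_1(z_j)w(Z_k\setminus z_j)-\sum_{j<j'}\ee_2(z_j,z_{j'})w(Z_k\setminus\{z_j,z_{j'}\}).
\end{multline}

The size of a function on the set where two particles can react is measured by
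\[
\|u\|_\sharp=\eps^{-3/2}\|\mathbf 1_{|x_1-x_2|\leq\eps}\,u\|.
\]
The definition of $V$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{V}
|\dual{\tilde u}{V_{12}u}|\lesssim\eps\|\tilde u\|_\sharp\|u\|_\sharp,\qquad\|V_{12}u\|\lesssim\eps^{-1/2}\|u\|_\sharp,\qquad\Big\|\int|V_{12}u|\,dz_2\Big\|\lesssim\eps\|u\|_\sharp.
\end{equation}
To estimate a term of \eqref{nk}, we first integrate in $z,z'$, using \eqref{residuals}. We then integrate in a variable among $z_1,z_2$ that does not appear in $w$. This yields
\begin{equation}\label{n-bound}
\|n_k\|_\sharp\lesssim\|w_{k-1}\|+k\eps\big(\|w_{k-2}\|+\|w_{k-3}\|\big)+k^2\eps^2\|w_{k-4}\|.
\end{equation}
The constants in \eqref{V} and \eqref{n-bound} do not depend on $k$.

\subsection{Estimate of the truncated hierarchy}

For $L\geq4$, the truncated hierarchy is $\partial_tw=\Pi_L\LL_tw$, with $w=\Pi_Lw$. In other words, it is \eqref{wk} for $k\leq L$, with $w_{L+1}=0$. For fixed $\eps$ it is a finite system of heat equations with bounded couplings, so it has an evolution operator $U(t,s)$.

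\begin{proposition}[$L^2$-estimate]\label{prop:L2}
Let $(\yy_k)$ be positive numbers such that $\yy_{k+1}\leq\yy_k$ and $\eps\yy_k\leq\yy_{k+2}$. Let $w$ solve the truncated hierarchy on $[s,T]$, with $\|w_k(s)\|\leq\yy_k$. Then, with constants that depend on $L$ but not on $s$ or $(\yy_k)$,
\begin{equation}\label{L2}
\|w_k(t)\|\lesssim\yy_k,\qquad\|w_k(t)\|_\sharp+\|n_k(t)\|_\sharp\lesssim(t-s)^{-3/4}\yy_{k-1},\qquad\|g_k(t)\|\lesssim(t-s)^{-3/4}\yy_k.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:L2}]
By Lemma~\ref{lem:heat}, $\|e^{-tH_k}u\|_\sharp\lesssim(t+\eps^2)^{-3/4}\|u\|$. The symmetry of $H_k$, the first bound in \eqref{V} and the semigroup property then give
\[
\|e^{-tH_k}V_{jj'}n_k^{jj'}\|\lesssim\frac{\eps\|n_k\|_\sharp}{(t+\eps^2)^{3/4}},\qquad\|e^{-tH_k}V_{jj'}n_k^{jj'}\|_\sharp\lesssim\frac{\eps\|n_k\|_\sharp}{(t+\eps^2)^{3/2}}.
\]
Set
\[
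\mathtt Y(t)=\max_{k\leq L}\sup_{s\leq\tau\leq t}\frac{\|w_k(\tau)\|}{\yy_k},\qquad\mathtt X(t)=\max_{2\leq k\leq L}\frac{\|w_k(t)\|_\sharp}{\yy_{k-1}}.
\]
From \eqref{n-bound}, \eqref{V}, \eqref{residuals} and the conditions on $(\yy_k)$, we get $\|n_k\|_\sharp\lesssim\yy_{k-1}\mathtt Y$ and $\|g_k\|\lesssim\yy_k(\mathtt X+\mathtt Y)$. We insert these bounds in Duhamel's formula for \eqref{wk}. Since $\int_0^\infty\eps(t+\eps^2)^{-3/2}dt=2$ and $\mathtt Y$ is non-decreasing,
\begin{align*}
\mathtt Y(t)&\lesssim1+\int_s^t(t-\tau)^{-3/4}\mathtt Y(\tau)d\tau+\int_s^t\mathtt X(\tau)d\tau,\\
\mathtt X(t)&\lesssim(t-s)^{-3/4}+\mathtt Y(t)+\int_s^t(t-\tau)^{-3/4}(\mathtt X+\mathtt Y)(\tau)d\tau.
\end{align*}
Substitute the first inequality in the second one. The singular Gronwall lemma gives $\mathtt X+\mathtt Y\lesssim(t-s)^{-3/4}$. The first inequality, with the same lemma, then gives $\mathtt Y\lesssim1$.
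\end{proof}

Let $w^L(t)=U(t,0)\Pi_L\mathsf E_{-\eta(0)}$, and let $v^L$, $\rho^L$ be associated with $w^L$ by \eqref{vw}. By \eqref{eta-small}, the proposition applies to $w^L$ with weights proportional to $\eps^{\lceil k/2\rceil}$. Hence \eqref{L2} holds for $w^L$ with $s=0$ and $\yy_k=\eps^{\lceil k/2\rceil}$, and
\begin{equation}\label{vL}
\|v_k^L(t)\|\lesssim\eps^{\lceil k/2\rceil},\qquad k\leq L.
\end{equation}

\section{An \texorpdfstring{$L^1$}{L1}-estimate by duality}\label{sec:duality}

\begin{theorem}[Truncation error]\label{th:duality}
There is an exponent $\vartheta>0$, depending on $T$ and on the data but not on $L$, such that
\begin{equation}\label{duality}
\sup_{0\leq t\leq T}\|\rho_k(t)-\rho_k^L(t)\|_{L^1(E^k)}\leq C_L\,\eps^{\vartheta(L-2)},\qquad k\leq L.
\end{equation}
\end{theorem}

The same bound follows for $v_k-v_k^L$. Since $L$ is arbitrary, \eqref{vL} then gives, for every $k$,
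\begin{equation}\label{chaos}
\sup_{0\leq t\leq T}\|v_k(t)\|_{L^1(E^k)}\leq C_k\,\eps^{\lceil k/2\rceil}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:duality}]
For $\zeta>0$, we use the Hilbert norm
\[
\|w\|_\zeta^2=\sum_kc_k\|w_k\|^2,\qquad c_k=\frac1{k!}\Big(\frac\zeta\eps\Big)^k,
\]
with scalar product $\dual\cdot\cdot_\zeta$. Unless another value is indicated, $\zeta=8\zeta_0$ and $\hat w_k=c_k^{1/2}\|w_k\|$. The kernel of degree $k$ of a product $vw$ is a sum of $2^k$ tensor products, so $\|(vw)_k\|^2\leq2^k\sum_j\binom kj\|v_j\|^2\|w_{k-j}\|^2$. The kernel of degree $2j$ of $\mathsf E_\eta$ is a sum over $(2j-1)!!\leq\sqrt{(2j)!}$ pairings. With \eqref{eta-small}, we obtain
\begin{equation}\label{algebra}
\|vw\|_{\zeta'}\leq\|v\|_{2\zeta'}\|w\|_{2\zeta'}\quad(\zeta'>0),\qquad\|\mathsf E_{\pm\eta}\|_{8\zeta_0}\leq2.
\end{equation}

\paragraph{Step 1. Energy estimate.} Let $M=\lfloor1/\eps\rfloor$, and let $w=\Pi_Mw$ have kernels in $H^2$. We claim that
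\begin{equation}\label{energy}
\dual{w}{\LL_tw}_\zeta\leq C_0\sum_k(k+1)\hat w_k^2,\qquad\|(1-\Pi_M)\LL_tw\|_\zeta\leq C_0\eps^{-3}\|w\|_\zeta,
\end{equation}
where $C_0$ depends only on $T$ and the data. All the constants in this step are independent of $k$.

For $j\leq4$ and $k\geq j$, $k\geq1$, we have $c_k/c_{k-j}\lesssim(\eps k)^{-j}$. Put $\check w_k=\sum_{j=1}^4\hat w_{k-j}$. If $\eps k\leq2$, then \eqref{n-bound} gives
\begin{equation}\label{n-Fock}
c_k^{1/2}\|n_k\|_\sharp\lesssim(\eps k)^{-1/2}\check w_k,\qquad c_k^{1/2}\|n_{k+1}\|_\sharp\lesssim\check w_{k+1}.
\end{equation}
The term $-H_kw_k$ contributes at most $-\mathcal V_k$ to $\dual w{\LL_tw}_\zeta$, where $\mathcal V_k=c_k\binom k2\dual{w_k}{V_{12}w_k}\geq0$. This dissipation absorbs the two singular terms. Indeed, the Cauchy--Schwarz inequality for $V\geq0$, together with \eqref{V} and \eqref{n-Fock}, gives
\[
c_k\binom k2|\dual{w_k}{V_{12}n_k}|\leq\tfrac12\mathcal V_k+Ck^2\eps\,c_k\|n_k\|_\sharp^2\leq\tfrac12\mathcal V_k+Ck\check w_k^2.
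\]
Since $c_k/c_{k+1}=\eps(k+1)/\zeta$, it also gives
\[
\frac{kc_k}\eps|\dual{w_k\otimes1}{V_{1,k+1}w_{k+1}}|\leq\frac{Ckc_k}{\sqrt\eps}\|w_k\|\dual{w_{k+1}}{V_{12}w_{k+1}}^{1/2}\leq\tfrac12\mathcal V_{k+1}+Ck\hat w_k^2.
\]
By \eqref{V}, \eqref{n-Fock} and \eqref{residuals}, the terms of \eqref{gk} containing $n_{k+1}$, $\ee_1$ and $\ee_2$ contribute at most
\[
C\hat w_k\big(k\check w_{k+1}+(\eps k)^{1/2}\hat w_{k-1}+k\hat w_{k-2}\big).
\]
Summing over $k$ proves the first bound in \eqref{energy}. The second one involves only the degrees $M<k\leq M+4$. It follows from the same estimates and the second bound in \eqref{V}.

\paragraph{Step 2. The backward equation.} Fix $t_0\leq T$, $k\leq L$, and a smooth symmetric function $h$ on $E^k$ with $|h|\leq1$. On configurations with $N$ particles, define
\[
\Phi_{t_0}=\eps^k\sum_{j_1,\dots,j_k\text{ distinct}}h(z_{j_1},\dots,z_{j_k}),\qquad\Phi_t=e^{-(t_0-t)H_N}\Phi_{t_0}.
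\]
The maximum principle gives $|\Phi_t|\leq(\eps N)^k$. So $\|\Phi_t\|_{L^2(\nu_t)}\leq C_L$, where $\nu_t$ is the Poisson law of intensity $a(t)/\eps$.

Let $I_j$ be the multiple integral of order $j$ with respect to the compensated Poisson measure, \cite[Chapter~12]{LP18}. Integrals of different orders are orthogonal. For symmetric $u$, the second moment of $I_j(u)$ is $j!\,\eps^{-j}\int u^2a^{\otimes j}$. Moreover $\prod(1+\eps\phi)=e^{\dual a\phi}\sum_jI_j((\eps\phi)^{\otimes j})/j!$. It follows that, if $\|v\|_{\zeta_0}<\infty$, the signed measure
\[
\nu_t[v]=\Big(\sum_j\frac1{j!}I_j(v_j/a^{\otimes j})\Big)\nu_t
\]
has the correlation series $e^{\dual a\phi}v$, and its density has norm at most $\|v\|_{\zeta_0}$ in $L^2(\nu_t)$. By \eqref{algebra}, the linear form
\begin{equation}\label{Lambda}
\Lambda_t(w)=\int\Phi_t\,d\nu_t[\mathsf E_{\eta(t)}w]\qquad\text{satisfies}\qquad|\Lambda_t(w)|\leq C_L\|w\|_{2\zeta_0}.
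\end{equation}
For a fixed polynomial $w$ with kernels in $H^2$, we have
\begin{equation}\label{Lambda-eq}
\frac d{dt}\Lambda_t(w)=-\Lambda_t(\LL_tw).
\end{equation}
Indeed, the derivative of $\int\Phi_td\nu_t[v_t]$ is the integral of $\Phi_t$ against $(\partial_t+H)\nu_t[v_t]$, where $H$ acts as $H_N$ on $N$ particles. The correlation series of this measure is the difference of the two sides of \eqref{BBGKY} for $\rho=e^{\dual a\phi}v_t$. When $v_t=\mathsf E_\eta w$, this difference is $-e^{\dual a\phi}\mathsf E_\eta\LL_tw$, by the computation leading to \eqref{L}.

To justify this differentiation, suppose first that $v_t$ is a polynomial. The $N$-particle density of $\nu_t[v_t]$ and its time derivative are then $O(C_\eps^N/N!)$ in $H^2$, and we may differentiate term by term. For $v_t=\mathsf E_\eta w$, apply this to $\Pi_nv_t$ and let $n\to\infty$. The commutator of $\Pi_n$ with the equation for $v$ involves only degrees within distance two of $n$, and for fixed $\eps$ its norm grows polynomially in $n$. On the other hand, the terms of $v_t$ decay geometrically in $\|\cdot\|_{\zeta_0}$, because $\|v_t\|_{4\zeta_0}$ is bounded. This proves \eqref{Lambda-eq}.

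\paragraph{Step 3. Subtraction of the truncated dynamics.} The number $\Lambda_{t_0}(w)=\dual{h}{(e^{\dual a\phi}\mathsf E_\eta w)_k}$ depends only on $w_0,\dots,w_k$. Put $\Lambda_t^L(w)=\Lambda_{t_0}(U(t_0,t)\Pi_Lw)$. Proposition~\ref{prop:L2} with constant weights gives
\begin{equation}\label{LambdaL}
|\Lambda^L_t(w)|\leq C_L\sum_{j\leq L}\|w_j\|\leq C_L\|w\|_{2\zeta_0}.
\end{equation}
The difference $\Psi_t=\Lambda_t-\Lambda_t^L$ vanishes at $t=t_0$ and satisfies
\begin{equation}\label{Psi}
\frac d{dt}\Psi_t(w)=-\Psi_t(\LL_tw)-\Lambda_t^L\big(\LL_t(1-\Pi_L)w\big).
\end{equation}
The only term of $\LL_t$ that lowers the degree is the one containing $w_{k+1}$ in \eqref{gk}. By \eqref{V} and the first inequality in \eqref{LambdaL}, the last term of \eqref{Psi} is therefore bounded by
\begin{equation}\label{small}
C_L\eps^{-3/2}\|w_{L+1}\|\leq C_L\tau\|w\|_\zeta,\qquad\tau:=\eps^{L/2-1}.
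\end{equation}
Write $\Psi_t(w)=\dual{\psi(t)}{w}_\zeta$. Since $\zeta=4\cdot2\zeta_0$, the bounds \eqref{Lambda} and \eqref{LambdaL} give
\begin{equation}\label{apriori}
\sum_j4^j\hat\psi_j(t)^2\leq\mathtt B^2,
\end{equation}
where $\mathtt B$ depends on $L$ but not on $\eps$, $h$ or $t_0$.

\paragraph{Step 4. An Osgood inequality.} By \eqref{Psi}, each $\psi_j$ solves a backward heat equation with zero terminal value and a right-hand side in $L^\infty_tL^2$. So $\psi_j\in H^1_tL^2\cap L^2_tH^2$, and we can take $w=\Pi_M\psi(t)$ in \eqref{Psi}. Set $\mathtt N=\|\Pi_M\psi\|_\zeta^2$. By \eqref{energy}, \eqref{small} and \eqref{apriori},
\[
-\tfrac12\mathtt N'\leq C_0\sum_{j\leq M}(j+1)\hat\psi_j^2+C_0\eps^{-3}2^{-M}\mathtt B^2+C_L\tau\mathtt B.
\]
After increasing $\mathtt B$, and for $\eps$ small, the last two terms add up to at most $\tau\mathtt B^2$. For every $\ell\geq0$, \eqref{apriori} also gives
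\[
\sum_{j\leq M}(j+1)\hat\psi_j^2\leq(\ell+1)\mathtt N+2^{-\ell}\mathtt B^2.
\]
Let $\mathtt u=e^{-2}(\mathtt N/\mathtt B^2+\tau)\leq1/e$, and choose $\ell$ such that $2^{-\ell}=\mathtt u$. We obtain
\[
-\mathtt u'\leq C_1\mathtt u\ln(1/\mathtt u),\qquad\mathtt u(t_0)\leq\tau,
\]
where $C_1$ depends only on $C_0$. In particular $C_1$ does not depend on $L$. Hence $\mathtt u(0)\leq\tau^{4\vartheta}$ with $\vartheta=\frac14e^{-C_1T}$, and
\[
\|\psi(0)\|_\zeta\leq e\mathtt B\tau^{2\vartheta}+2^{-M}\mathtt B\leq C_L\eps^{\vartheta(L-2)}.
\]
Finally, take $w=\mathsf E_{-\eta(0)}$, which has norm at most $2$. Then $\Lambda_0(w)=\int\Phi_0d\nu_0=\dual h{\rho_k(t_0)}$ and $\Lambda_0^L(w)=\dual h{\rho_k^L(t_0)}$. Taking the supremum over $h$ gives \eqref{duality}.
\end{proof}

\section{Expansions at order \texorpdfstring{$\eps$}{epsilon}}\label{sec:expansion}

\subsection{The particle system}

\begin{proof}[Proof of Theorem~\ref{th:expansion}] We first reduce the statement to the expansions of $v_1$ and $v_2$.

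\paragraph{Step 1. Moments.} With $\phi_\eps=(e^{\eps\phi}-1)/\eps$, we have the identity of formal series
\[
\E e^{\dual{\mu^\eps-a}{\phi}}=e^{\dual{a}{\phi_\eps-\phi}}v(\phi_\eps).
\]
The term of degree $j$ in $\phi_\eps$ is $O(\eps^{j-1})$. So \eqref{chaos} gives $\E\dual{\mu^\eps-a}{\phi}^j=O(\eps^{\lceil j/2\rceil})$ for every $j$. The first two moments are
\[
\E\dual{\mu^\eps-a}{\phi}=\dual{v_1}\phi,\qquad\E\dual{\mu^\eps-a}{\phi}^2=\eps\dual{a+v_1}{\phi^2}+\dual{v_2}{\phi\otimes\phi}.
\]
By polarization and Taylor's formula with a remainder of order four, it is enough to prove
\begin{equation}\label{goal}
v_2=\eps G+O_{\rm w}(\eps^2),\qquad v_1=\eps b+O_{\rm w}(\eps^{1+\gamma}).
\end{equation}
Here $O_{\rm w}$ denotes a bound in $H^{-s}$, uniform on $[0,T]$, for some universal $s$.

Fix $L\geq4$ with $\vartheta(L-2)\geq2$. By Theorem~\ref{th:duality} we may replace $v$ by $v^L$, and we drop the index $L$. Then $w_0=1$, $v_1=w_1$, $v_2=w_2+\eta$, and \eqref{L2} holds with $\yy_1=\yy_2=\eps$ and $\yy_3=\eps^2$.

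We use two elementary facts. First, by Fourier expansion, a bound $O_{\rm w}$ can be checked on test functions $\phi$ or $\phi\otimes\psi$, provided the constants are controlled by their $C^{n_0}$-norms. Second, if $u(t)=\int_0^t(\J-H_2^0)u+\mathcal E(t)$ with $\mathcal E=O_{\rm w}(c)$, then $u=O_{\rm w}(c)$. Indeed, $u-\mathcal E$ solves a linear parabolic system with smooth coefficients and source $(\J-H_2^0)\mathcal E$. The same holds for the operator $\kappa\Delta+f'(a)$.

\paragraph{Step 2. The pair correlation.} Put $\mathcal C=g_2+\ee_2$. By \eqref{wk} and \eqref{eta-eq},
\begin{equation}\label{v2}
(\partial_t+H_2^0)v_2=\mathcal C-V(w_2+n_2)-\eps\TT(a\otimes a).
\end{equation}
By Lemma~\ref{lem:T}, $-\eps\TT(a\otimes a)=\eps\iota_0S+O_{\rm w}(\eps^2)$. By \eqref{V} and \eqref{L2}, $V(w_2+n_2)$ is $O(\eps^2t^{-3/4})$ in $L^1$. The first assertion of \eqref{goal} will therefore follow from
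\begin{equation}\label{Eps}
\mathcal E(t):=\int_0^t(\mathcal C-\J v_2)=O_{\rm w}(\eps^2).
\end{equation}
To prove \eqref{Eps}, fix smooth functions $\phi$, $\psi$ and integrate the third variable against $\psi$:
\[
w^\psi=\int w_3\psi(z_3)dz_3,\qquad n^\psi=\int n_3\psi(z_3)dz_3,\qquad c^\psi=\int v_2(\cdot,z)\psi(z)dz.
\]
Since $\|\ee_1\|\|w_1\|\lesssim\eps^2$, formula \eqref{gk} gives
\begin{equation}\label{C}
\dual{\mathcal C}{\phi\otimes\psi}=-\dual{\phi\otimes1}{\eps^{-1}V(w^\psi+n^\psi)}-\dual{\psi\otimes1}{\eps^{-1}V(w^\phi+n^\phi)}+O(\eps^2).
\end{equation}
Equation \eqref{wk} with $k=3$ gives $(\partial_t+H_2^0)w^\psi+V(w^\psi+n^\psi)=g^\psi$, where
\[
g^\psi=\int\Big[\Big(g_3-\sum_{j=1,2}V_{j3}(w_3+n_3^{j3})\Big)\psi(z_3)+w_3\,\kappa\Delta\psi(z_3)\Big]dz_3.
\]
By \eqref{L2} and the last bound in \eqref{V}, $\|w^\psi\|\lesssim\eps^2$ and $\|g^\psi\|\lesssim\eps^2t^{-3/4}$. The function $\K\TT(\phi\otimes1)$ is bounded in $L^2$, so Lemma~\ref{lem:collision} yields
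\[
\int_0^t\dual{\phi\otimes1}{\eps^{-1}V(w^\psi+n^\psi)}=\int_0^t\dual{\TT(\phi\otimes1)}{n^\psi}+O(\eps^2).
\]
By \eqref{nk}, $n^\psi$ equals $a\otimes c^\psi+c^\psi\otimes a$ up to two terms containing both $\eta$ and $w_1$. These terms are $O(\eps^2)$ for $\|\cdot\|_\sharp$, and $|\dual{\TT h}{u}|\lesssim\|u\|_\sharp$ by Lemma~\ref{lem:T}. With \eqref{T2} and $\|c^\psi\|\lesssim\eps$, we get
\[
\dual{\TT(\phi\otimes1)}{n^\psi}=-\dual{\phi}{f'(a)c^\psi}+O(\eps^2).
\]
Inserting this and the symmetric formula in \eqref{C} proves \eqref{Eps}.

\paragraph{Step 3. The mean.} For $k=1$, \eqref{wk} reads
\begin{equation}\label{v1}
\partial_tv_1-\kappa\Delta v_1=-\eps^{-1}\Pm V(w_2+n_2)-\ee_1,\qquad n_2=a\otimes v_1+v_1\otimes a.
\end{equation}
We apply Lemma~\ref{lem:collision} to $w_2$, with $h=\phi\otimes1$. By the definition of $\ee_2$, we have $g_2+(\omega-\partial_t)w_2=\mathcal C+(\omega-\partial_t)v_2$. Moreover $v_2(0)=0$. Using \eqref{T2}, we obtain
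\begin{equation}\label{mean}
\int_0^t\dual{h}{\eps^{-1}V(w_2+n_2)}=-\int_0^t\dual\phi{f'(a)v_1}+\dual{\K\TT h}{\Xi(t)}+O(\eps^2),
\end{equation}
where
\[
\Xi(t)=\int_0^t(\omega+\J)v_2-v_2(t)+\mathcal E(t).
\]
By \eqref{G}, the corresponding quantity for $G$ is
\[
\Xi^0(t)=\int_0^t(\omega+\J)G-G(t)=(\omega+H_2^0)\int_0^t\tilde G,
\]
and it is bounded in $L^2$. The difference $\Xi-\eps\Xi^0$ is $O(\eps)$ in $L^2$ by \eqref{L2}, and $O_{\rm w}(\eps^2)$ by Step~2. By interpolation it is $O(\eps^{1+\gamma})$ in $H^{-1/4}$, for a universal $\gamma\in(0,1/2]$. Now \eqref{source2} and \eqref{T1} give
\[
\dual{\K\TT h}{\Xi(t)}=\eps\dual{\K\iota_0R_*h^0}{\Xi^0(t)}+O(\eps^{1+\gamma})=\eps\int_0^t\dual{\phi}{\Pm R_*\tilde G|_{x=y}}+O(\eps^{1+\gamma}).
\]
We combine this with \eqref{v1}, \eqref{mean}, the expansion of $\ee_1$ in \eqref{residuals}, and Lemma~\ref{lem:fp}. The result is
\[
v_1(t)=\int_0^t\big(\kappa\Delta v_1+f'(a)v_1-\eps\Pm R_*G^{\rm fp}\big)+O_{\rm w}(\eps^{1+\gamma}).
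\]
Comparison with \eqref{b} completes the proof of \eqref{goal}.
\end{proof}

\subsection{The stochastic system}

\begin{proposition}\label{prop:SPDE}
For $\eps^{1/3}\leq\delta\leq1/8$, the expansion \eqref{expansion} holds with $u^{\eps,\delta}$ in place of $\mu^\eps$, and with the remainder $O(\eps\delta^{1/2}+\eps^2\delta^{-6})$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:SPDE}]
Let $\hat\eps=(\eps\delta^{-3})^{1/2}\leq1$. For a random field, $O(\cdot)$ refers here to the norms $\sup_{t,z}\|\cdot\|_{L^p(\Omega)}$, for every $p<\infty$. Let $Y$ be the Gaussian solution of
\[
dY=(\kappa\Delta+f'(a))Ydt+\theta_\delta*d\mathcal M(a),\qquad Y(0)=\theta_\delta*(\sqrt{a_0}\,W_0),
\]
and let $\mathsf C^\delta(t,x,y)=\E[Y(t,x)\otimes Y(t,y)]$.

\paragraph{Expansion in the noise.} We have $\int_0^T\|e^{t\kappa_i\Delta}\theta_\delta\|_{H^1}^2dt\lesssim\delta^{-3}$. Consider the stochastic convolution in \eqref{SS}, with the square roots replaced by predictable coefficients of size $O(c)$. By the Burkholder--Davis--Gundy and Minkowski inequalities, it is $O(\hat\eps c)$. The two counterterms in \eqref{product} carry a factor $O(\hat\eps^2)$, and the other coefficients are smooth functions of $u$ with bounded derivatives.

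Let $u^\pm$ be the solutions driven by $\pm(W_0,W,B)$. They have the same law. Set $U^{\rm e}=\frac12(u^++u^-)-a$ and $U^{\rm o}=\frac12(u^+-u^-)$. We apply Gronwall's lemma to the mild formulations three times.
\begin{itemize}
\item The equations for $u^\pm-a$ give $u^\pm-a=O(\hat\eps)$.
\item In the equation for $U^{\rm e}$, the reaction term is then $f'(a)U^{\rm e}+O(\hat\eps^2)$ and the noise coefficients are $O(\hat\eps)$. So $U^{\rm e}=O(\hat\eps^2)$.
\item In the equation for $U^{\rm o}$, the reaction term is then $f'(a)U^{\rm o}+O(\hat\eps^3)$, and the noise coefficients are those of $Y$ up to $O(\hat\eps^2)$. So $U^{\rm o}=\sqrt\eps\,Y+O(\hat\eps^3)$.
\end{itemize}
For a $C^4$ function $\Upsilon$ with polynomially bounded derivatives, Taylor's formula now gives
\begin{equation}\label{Taylor}
\tfrac12\big[\Upsilon(u^+)+\Upsilon(u^-)\big]=\Upsilon(a)+\Upsilon'(a)U^{\rm e}+\tfrac\eps2\Upsilon''(a)(Y,Y)+O(\hat\eps^4).
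\end{equation}
We apply \eqref{Taylor} to the reaction term and take expectations. This gives $\E U^{\rm e}=\eps b^\delta+O(\hat\eps^4)$, where $b^\delta$ solves \eqref{b} with $G^{\rm fp}$ replaced by
\begin{equation}\label{fpdelta}
G^{{\rm fp},\delta}(t,x)=\mathsf C^\delta(t,x,x)-\diag(\theta_\delta*\theta_\delta*a)-c_\theta\delta^{-1}D^{-1}S.
\end{equation}
The same formula, applied to $F(\dual\cdot\varphi)$, gives \eqref{expansion} with $b^\delta$ and $\mathsf C^\delta$ in place of $b$ and $\mathsf C$, and with the remainder $O(\hat\eps^4)$. It remains to show that
\begin{equation}\label{goal2}
\mathsf C^\delta-\mathsf C=O_{\rm w}(\delta^{1/2}),\qquad\|G^{{\rm fp},\delta}-G^{\rm fp}\|_{L^1(0,T;L^2)}\lesssim\delta^{1/2}.
\end{equation}

\paragraph{The covariance.} By It\^o's formula,
\[
(\partial_t+H_2^0-\J)\mathsf C^\delta=(\theta_\delta\otimes\theta_\delta)*\Big[2\nabla_x\cdot\nabla_y\,\iota_0\diag(\kappa a)+\iota_0\sum_\alpha r_\alpha(a)\ell_\alpha\otimes\ell_\alpha\Big].
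\]
Let $G^\delta=\mathsf C^\delta-(\theta_\delta\otimes\theta_\delta)*\iota_0\diag(a)$. Then $G^\delta(0)=0$, and the first two terms of \eqref{fpdelta} add up to $G^\delta(t,x,x)$. Using $(\nabla_x+\nabla_y)^2\iota_0s=\iota_0\Delta s$ and \eqref{RD}, we find
\[
(\partial_t+H_2^0-\J)G^\delta=\iota_\delta\sigma_\delta,\qquad\sigma_\delta(x,\xi)=\int\theta(\xi')\theta(\xi-\xi')\,\mathsf s(x,x+\delta\xi,x+\delta\xi')d\xi',
\]
where
\[
\mathsf s(x,y,x')=f'(a(x))\diag(a(x'))+\diag(a(x'))f'(a(y))^{\mathsf T}+\sum_\alpha r_\alpha(a(x'))\big(\ell_\alpha\otimes\ell_\alpha-\diag\ell_\alpha\big).
\]
For $\alpha=(i,j,k,l)$ we have $\diag(a)\nabla r_\alpha(a)=r_\alpha(a)(\mathbf e_i+\mathbf e_j)$. Hence
\[
\mathsf s(x,x,x)=\sum_\alpha r_\alpha(a)\big(\mathbf e_k\otimes\mathbf e_l+\mathbf e_l\otimes\mathbf e_k-\mathbf e_i\otimes\mathbf e_j-\mathbf e_j\otimes\mathbf e_i\big)=S(x).
\]
So the noise \eqref{noise} creates the same pair correlations as the encounters do.

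Since $\theta$ is even, $\sigma_\delta=(\theta*\theta)(\xi)S(x)+\delta\sigma^1+O(\delta^2)$ with $\sigma^1$ odd, and this expansion can be differentiated in $t$ and $x$. We evaluate \eqref{source3} at $\xi=0$, where odd functions vanish, and obtain
\begin{equation}\label{counter}
\K\iota_\delta\sigma_\delta(x,x)=c_\theta\delta^{-1}D^{-1}S+\Gamma S+O(\delta).
\end{equation}
By \eqref{source2}, $\K\iota_\delta\sigma_\delta-\K\iota_0S=O(\delta^{1/2})$ in $C^1([0,T];L^2)$. The function $\tilde G^\delta=G^\delta-\K\iota_\delta\sigma_\delta$ solves \eqref{Gtilde} with $\iota_\delta\sigma_\delta$ in place of $\iota_0S$. Therefore
\[
\|\tilde G^\delta-\tilde G\|+t^{7/8}\|\tilde G^\delta-\tilde G\|_{H^{7/4}}\lesssim\delta^{1/2}.
\]
Together with \eqref{counter} and Lemma~\ref{lem:fp}, this proves \eqref{goal2}.
\end{proof}

\subsection{Diffusion-approximation}

Theorem~\ref{th:main} follows by subtracting the expansions of Theorem~\ref{th:expansion} and Proposition~\ref{prop:SPDE}.

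\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
By \eqref{Gtilde}, $\tilde G(t)+e^{-tH_2^0}\K\iota_0S(0)$ is bounded in $H^{7/4}$. Up to a term bounded in $L^2$, $G^{\rm fp}(t)$ is thus obtained from $S(0)$ by the Fourier multiplier
\[
-\sum_{p'\in2\pi\Z^3}\frac{e^{-t\mathsf h(p,p')}}{\omega+\mathsf h(p,p')},
\]
with $\mathsf h$ given by \eqref{symbol}. The sum is $O(t^{-1/2})$ uniformly in $p$. For fixed $p$ and $t\to0$, it is equivalent to
\[
\frac1{(2\pi)^3}\int_{\R^3}\frac{e^{-tD|p'|^2}}{D|p'|^2}dp'=\frac1{4\pi^{3/2}D^{3/2}\sqrt t}.
\]
By \eqref{b}, $t^{-1/2}b(t)\to\frac12\pi^{-3/2}\Pm R_*D^{-3/2}S(0)$. By Remark~\ref{rk:four}, $\Pm R_*D^{-s}S=\mathsf kd_sf(a)$, and the first assertion follows.

If the last term of \eqref{product} is omitted, the proof of Proposition~\ref{prop:SPDE} is unchanged, except that the last term of \eqref{fpdelta} disappears. Then $b^\delta=b+\delta^{-1}b_1+O(\delta^{1/2})$, where
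\[
\partial_tb_1-\kappa\Delta b_1=f'(a)b_1-c_\theta\mathsf kd_1f(a),\qquad b_1(0)=0.
\]
This proves the second assertion.
\end{proof}

\appendix

\section{Smoothing by the \texorpdfstring{$k$}{k}-particle semigroup}\label{sec:app}

\begin{lemma}\label{lem:heat}
For $k\geq2$, there is a constant $C_k$, independent of $\eps$, such that
\[
\|e^{-tH_k}u\|_\sharp\leq C_k(t+\eps^2)^{-3/4}\|u\|,\qquad0\leq t\leq T.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
We use the following form of \cite[Theorem~3.25]{CKS87}. Let $\mathscr E$ be a regular symmetric Dirichlet form with carr\'e du champ $\mathscr G$, and suppose that Nash's inequality $\|u\|_2^{2+4/d}\leq C\mathscr E(u)\|u\|_1^{4/d}$ holds. Then the transition density satisfies
\[
p_t(Z,Z')\leq C't^{-d/2}\exp\Big(-|\psi(Z)-\psi(Z')|+C't\max_\pm\|e^{\mp2\psi}\mathscr G(e^{\pm\psi})\|_\infty\Big)
\]
for every continuous compactly supported $\psi$ in the domain of $\mathscr E$, where $C'$ depends only on $C$ and $d$.

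We apply this to the form of $H_k$ on $(\R^3\times I)^k$, with $V$ extended periodically. Since $V\geq0$, Nash's inequality holds with $d=3k$, uniformly in $\eps$. Let $X,X'\in\R^{3k}$ be the positions in $Z,Z'$, and take $\psi=c\,(|X-X'|-|\cdot-X|)^+$ with $c>0$. Reactions do not move the particles, so they do not contribute to $\mathscr G(e^{\pm\psi})$, and the maximum above is $O(c^2)$. Optimizing in $c$ gives
\[
p_t(Z,Z')\leq C_kt^{-3k/2}\exp\big(-|X-X'|^2/(C_kt)\big).
\]
After periodization, $|e^{-tH_k}u|\leq C_ke^{C_kt\Delta}\bar u$, where $\Delta$ is the Laplacian of $\T^{3k}$ and $\bar u$ is the sum of $|u|$ over the species. The heat semigroup maps $L^2$ to $L^\infty$ in the variable $x_1\in\T^3$ with norm $O(t^{-3/4})$, and it is a contraction of $L^2$ in the other variables. Hence $\|e^{-tH_k}u\|_\sharp\lesssim t^{-3/4}\|u\|$. For $t\leq\eps^2$, we use instead $\|e^{-tH_k}u\|_\sharp\leq\eps^{-3/2}\|u\|$.
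\end{proof}

\begin{thebibliography}{AGHH05}

\bibitem[AGHH05]{AGHH05}
S.~Albeverio, F.~Gesztesy, R.~H{\o}egh-Krohn, and H.~Holden.
\newblock {\em Solvable models in quantum mechanics}.
\newblock AMS Chelsea Publishing, second edition, 2005.

\bibitem[BDJ24]{BDJ24}
D.~Bresch, M.~Duerinckx, and P.-E. Jabin.
\newblock A duality method for mean-field limits with singular interactions.
\newblock arXiv:2402.04695, 2024.

\bibitem[BdOS15]{BdOS15}
N.~Benedikter, G.~de~Oliveira, and B.~Schlein.
\newblock Quantitative derivation of the Gross--Pitaevskii equation.
\newblock {\em Comm. Pure Appl. Math.}, 68(8):1399--1482, 2015.

\bibitem[CF23]{CF23}
F.~Cornalba and J.~Fischer.
\newblock The Dean--Kawasaki equation and the structure of density fluctuations in systems of diffusing particles.
\newblock {\em Arch. Ration. Mech. Anal.}, 247:76, 2023.

\bibitem[CFIR23]{CFIR23}
F.~Cornalba, J.~Fischer, J.~Ingmanns, and C.~Raithel.
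\newblock Density fluctuations in weakly interacting particle systems via the Dean--Kawasaki equation.
\newblock arXiv:2303.00429, 2023.

\bibitem[CKS87]{CKS87}
E.~A. Carlen, S.~Kusuoka, and D.~W. Stroock.
\newblock Upper bounds for symmetric Markov transition functions.
\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 23:245--287, 1987.

\bibitem[DJP25]{DJP25}
A.~Djurdjevac, X.~Ji, and N.~Perkowski.
\newblock Weak error of Dean--Kawasaki equation with smooth mean-field interactions.
\newblock arXiv:2502.20929, 2025.

\bibitem[DKP22]{DKP22}
A.~Djurdjevac, H.~Kremp, and N.~Perkowski.
\newblock Weak error analysis for a nonlinear SPDE approximation of the Dean--Kawasaki equation.
\newblock arXiv:2212.11714, 2022.

\bibitem[DMFL86]{DMFL86}
A.~De~Masi, P.~A. Ferrari, and J.~L. Lebowitz.
\newblock Reaction-diffusion equations for interacting particle systems.
\newblock {\em J. Statist. Phys.}, 44:589--644, 1986.

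\bibitem[DMP91]{DMP91}
A.~De~Masi and E.~Presutti.
\newblock {\em Mathematical methods for hydrodynamic limits}.
\newblock Lecture Notes in Mathematics 1501. Springer, 1991.

\bibitem[Doi76]{Doi76}
M.~Doi.
\newblock Stochastic theory of diffusion-controlled reaction.
\newblock {\em J. Phys. A}, 9:1479--1495, 1976.

\bibitem[DPZ14]{DPZ14}
G.~Da~Prato and J.~Zabczyk.
\newblock {\em Stochastic equations in infinite dimensions}.
\newblock Cambridge University Press, second edition, 2014.

\bibitem[DYK18]{DYK18}
A.~Donev, C.-Y. Yang, and C.~Kim.
\newblock Efficient reactive Brownian dynamics.
\newblock {\em J. Chem. Phys.}, 148:034103, 2018.

\bibitem[EC09]{EC09}
R.~Erban and S.~J. Chapman.
\newblock Stochastic modelling of reaction-diffusion processes: algorithms for bimolecular reactions.
\newblock {\em Phys. Biol.}, 6:046001, 2009.

\bibitem[FD76]{FD76}
B.~U. Felderhof and J.~M. Deutch.
\newblock Concentration dependence of the rate of diffusion-controlled reactions.
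\newblock {\em J. Chem. Phys.}, 64:4551--4558, 1976.

\bibitem[GS02]{GS02}
I.~V. Gopich and A.~Szabo.
\newblock Kinetics of reversible diffusion influenced reactions: the self-consistent relaxation time approximation.
\newblock {\em J. Chem. Phys.}, 117:507--517, 2002.

\bibitem[GTS11]{GTS11}
R.~Grima, P.~Thomas, and A.~V. Straube.
\newblock How accurate are the nonlinear chemical Fokker--Planck and chemical Langevin equations?
\newblock {\em J. Chem. Phys.}, 135:084103, 2011.

\bibitem[HHP14]{HHP14}
S.~Hellander, A.~Hellander, and L.~Petzold.
\newblock Reaction rates for mesoscopic reaction-diffusion kinetics.
\newblock arXiv:1411.0611, 2014.

\bibitem[HIMS22]{HIMS22}
M.~Heldman, S.~Isaacson, J.~Ma, and K.~Spiliopoulos.
\newblock Fluctuation analysis for particle-based stochastic reaction-diffusion models.
\newblock arXiv:2206.10819, 2022.

\bibitem[HR07]{HR07}
A.~Hammond and F.~Rezakhanlou.
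\newblock The kinetic limit of a system of coagulating Brownian particles.
\newblock {\em Arch. Ration. Mech. Anal.}, 185:1--67, 2007.

\bibitem[KJ26]{KJ26}
N.~Khoury and P.-E. Jabin.
\newblock Quantitative estimates for mean-field limits and correlation functions through a duality framework.
\newblock arXiv:2605.02058, 2026.

\bibitem[KLvR19]{KLvR19}
V.~Konarovskyi, T.~Lehmann, and M.-K. von Renesse.
\newblock Dean--Kawasaki dynamics: ill-posedness vs.\ triviality.
\newblock {\em Electron. Commun. Probab.}, 24, 2019.

\bibitem[LN80]{LN80}
R.~Lang and X.-X. Nguyen.
\newblock Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann--Grad-limit.
\newblock {\em Z. Wahrsch. Verw. Gebiete}, 54:227--280, 1980.

\bibitem[LP18]{LP18}
G.~Last and M.~Penrose.
\newblock {\em Lectures on the Poisson process}.
\newblock Cambridge University Press, 2018.

\bibitem[LV24]{LV24}
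M.~Leocata and J.~Vovelle.
\newblock Global solutions to quadratic systems of stochastic reaction-diffusion equations in space-dimension two.
\newblock arXiv:2404.05360, 2024.

\bibitem[PPS19]{PPS19}
T.~Paul, M.~Pulvirenti, and S.~Simonella.
\newblock On the size of chaos in the mean field dynamics.
\newblock {\em Arch. Ration. Mech. Anal.}, 231:285--317, 2019.

\bibitem[RR10]{RR10}
M.~Ranjbar and F.~Rezakhanlou.
\newblock Equilibrium fluctuations for a model of coagulating-fragmenting planar Brownian particles.
\newblock {\em Comm. Math. Phys.}, 296:769--826, 2010.

\bibitem[Sou18]{Sou18}
Ph.~Souplet.
\newblock Global existence for reaction-diffusion systems with dissipation of mass and quadratic growth.
\newblock {\em J. Evol. Equ.}, 18(4):1713--1720, 2018.

\bibitem[Szn87]{Szn87}
A.-S. Sznitman.
\newblock Propagation of chaos for a system of annihilating Brownian spheres.
\newblock {\em Comm. Pure Appl. Math.}, 40:663--690, 1987.

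\bibitem[WF12]{WF12}
A.~A. Winkler and E.~Frey.
\newblock Validity of the law of mass action in three-dimensional coagulation processes.
\newblock {\em Phys. Rev. Lett.}, 108:108301, 2012.

\end{thebibliography}

\end{document}
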